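\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}
\usepackage[noabbrev,capitalize,nameinlink]{cleveref}
\usepackage[a4paper,margin=2.2cm]{geometry}

\newcommand{\G}{\mathbb G}
\newcommand{\W}{\mathbb W}
\newcommand{\hh}{\mathbb H}
\newcommand{\rr}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\divv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{The Bernstein problem in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C17, 53A10, 35R03, 49Q05}
\keywords{Minimal surfaces; Bernstein problem; Carnot groups; partial regularity}

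\begin{document}
\begin{abstract}
Every non-abelian Carnot group other than $\hh^1$, with any left-invariant sub-Riemannian metric, contains a global perimeter minimizer whose boundary is smooth, non-characteristic and not a vertical hyperplane. The main tool is an $\eps$-regularity theorem for perimeter minimizers, valid in a class of groups which includes $\hh^n$ for $n\geq2$.
\end{abstract}
\maketitle

\section{Introduction}
The \emph{Bernstein problem} asks whether global minimizers of the perimeter are flat. In $\rr^m$ this is so for $m\leq 7$ \cite{Simons}. For $m\geq8$ there are non-flat minimizers with smooth boundary \cite{BDG,HS}, and for $m\geq 9$ the boundary can be an entire graph \cite{BDG}. By a theorem of Moser \cite{Moser}, such a graph never has bounded slope.

\medskip
The question makes sense in any Carnot group $\G$. Here the Lie algebra is stratified as $V_1\oplus\cdots\oplus V_s$, and a scalar product on $V_1$ determines the horizontal perimeter. We call $m=\dim V_1$ the \emph{rank} of $\G$. The flat objects are the \emph{vertical hyperplanes}. Since characteristic points produce non-flat minimal cones already in the first Heisenberg group $\hh^1$, it is customary to exclude them (cf. \cite{GPV}). Accordingly, we say that $\G$ has the \emph{Bernstein property} if every smooth, connected, non-characteristic hypersurface which bounds a global perimeter minimizer is a vertical hyperplane. We refer to \Cref{sec_prel} for the definitions.

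\medskip
The group $\hh^1$ has the Bernstein property, by the work of Danielli, Garofalo, Nhieu and Pauls \cite{DGNP} and of Hurtado, Ritor\'e and Rosales \cite{HRR}. Barone Adesi, Serra Cassano and Vittone \cite{BSV} had earlier treated intrinsic graphs in $\hh^1$, and had obtained counterexamples in $\hh^n$, $n\geq5$, by lifting those of \cite{BDG}. Recently, Giovannardi and Verzellesi \cite{GV} constructed a non-flat, minimizing, entire intrinsic graph in every $\hh^n$ with $n\geq2$. Their result concerns the standard metric, and their proof makes essential use of its rotational symmetry.

\medskip
In this paper we decide the Bernstein property for all Carnot groups and all metrics. We call \emph{bracket form} any of the non-zero skew-symmetric forms
\[
\omega_\xi(X,Y)=\xi([X,Y]),\qquad X,Y\in V_1,\quad \xi\in V_2^*\setminus\{0\}.
\]
If $\omega_\xi$ has rank $2n$, its non-zero eigenvalues are $\pm ia_1,\ldots,\pm ia_n$, and we call $a_1,\ldots,a_n>0$ its \emph{weights}. The standard metric of $\hh^n$ corresponds to equal weights.

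\begin{theorem}\label{thm_main}
Let $\G$ be a non-abelian Carnot group which is not isomorphic to $\hh^1$, with any left-invariant sub-Riemannian metric. There exists $S\subseteq\G$ with the following properties.
\begin{enumerate}
\item $S$ is a smooth, connected, properly embedded hypersurface without boundary;
\item $S$ is non-characteristic;
\item $S$ is the boundary of a global perimeter minimizer;
\item $S$ is not a vertical hyperplane;
\item $S$ is an entire, smooth intrinsic graph, provided that $m\notin\{6,8\}$, or that some bracket form is degenerate, or that some bracket form has all its weights equal with at most one exception.
\end{enumerate}
Consequently, a Carnot group has the Bernstein property if and only if it is $\rr^m$, with $m\leq7$, or $\hh^1$.
\end{theorem}

In particular, \Cref{thm_main} contains the existence statement of \cite[Theorem 1.1]{GV}. When a bracket form is degenerate, or when $m=2$, we give explicit examples. The difficult case is that of a Heisenberg group with arbitrary weights. There we follow \cite{GV} in looking for a hypersurface invariant under $n$ commuting translations, which leads to the next result.

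\begin{theorem}\label{thm_pde}
Let $n\geq2$ and $a_1,\ldots,a_n>0$. There exists $u\in C^\infty(\rr^n)$, odd in $x_1$, such that
\begin{equation}\label{eq_target}
\divv\left(\frac{Du}{\sqrt{|Du|^2+\sum_{i}a_i^2x_i^2}}\right)=0\quad\text{on }\rr^n,\qquad \frac{\partial u}{\partial x_1}(0)>0.
\end{equation}
If $a_2=\cdots=a_n$, then moreover $\partial u/\partial x_1>0$ on $\rr^n$ and $u\to\pm\infty$ as $x_1\to\pm\infty$.
\end{theorem}

The equation degenerates at the origin. In \cite{GV}, smoothness there comes from a uniform lower bound on $\partial u/\partial x_1$ and from the theorem of Capogna, Citti and Manfredini \cite{CCM} on Lipschitz vanishing viscosity solutions. For general weights we have no such bound. We replace it with a regularity theorem for arbitrary minimizers.

\begin{theorem}\label{thm_reg}
Let $\G$ be a non-abelian Carnot group in which no bracket form has rank two. Let $E$ be a perimeter minimizer in an open set $U\subseteq\G$.
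\begin{enumerate}
\item If some blow-up of $E$ at $p\in\partial E\cap U$ is a vertical half-space, then $\partial E$ is a $C^\infty$, non-characteristic hypersurface near $p$. In particular, this conclusion holds outside a relatively closed subset of $U$ of zero perimeter measure.
\item If $U=\G$ and some blow-down of $E$ is a vertical half-space, then $E$ is a vertical half-space.
\end{enumerate}
\end{theorem}

The groups in \Cref{thm_reg} are \emph{hypergenerated} in the sense of \cite{LNPV}, and \emph{plentiful} \cite{PSV} when $s=2$. To our knowledge, the theorem is new even in the standard $\hh^n$, $n\geq2$, where the Lipschitz approximation \cite{Monti} and the height estimate \cite{MV} were available. It also allows us to determine where Moser's theorem survives for small slopes.

\begin{theorem}\label{thm_slope}
Let $\G$ be as in \Cref{thm_main}. The following are equivalent.
\begin{enumerate}
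\item No bracket form has rank two.
\item There exists $L>0$ such that every entire, smooth intrinsic graph of slope at most $L$ which bounds a global perimeter minimizer is a vertical hyperplane.
\end{enumerate}
\end{theorem}

Two questions are left open. We do not know whether the proviso in item (5) of \Cref{thm_main} can be removed. Nor do we know whether $L$ can be taken arbitrarily large in $\hh^n$, $n\geq2$.

\medskip
The proof of \Cref{thm_reg,thm_pde} consists of four steps.
\begin{enumerate}
\item We show that, from most of its points, a flat minimizing boundary is seen inside a thin cone.
\item We use the potential of this set of points as a barrier, and obtain compactness for the rescaled height. This is Landis' growth lemma \cite{Landis}, which was brought to linear sub-elliptic equations in \cite{GuT,Tralli}. It replaces the Alexandrov--Bakelman--Pucci estimate in the scheme of Savin \cite{Savin}.
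\item We improve the flatness to every order, using approximate polynomial solutions as in \cite{DS}. This gives \Cref{thm_reg}.
\item We obtain $u$ by rescaling solutions of Dirichlet problems. A local barrier shows that the associated minimizer has a flat blow-up at the origin, so that \Cref{thm_reg} applies.
\end{enumerate}

\section{Preliminaries}\label{sec_prel}
\subsection{Carnot groups}
We refer to \cite{BLU} for the basic theory. We identify $\G$ with its Lie algebra by exponential coordinates, so that the Haar measure is the Lebesgue measure. We denote by $\delta_r$ the dilations, by $Q$ the homogeneous dimension, and by $d$ the Carnot--Carath\'eodory distance, with open balls $B_r(p)$. We set
\[
q=Q-1,\qquad \|p\|=d(0,p),\qquad B_r=B_r(0).
\]
On bounded sets, $C^{-1}|p-p'|\leq d(p,p')\leq C|p-p'|^{1/s}$. An orthonormal basis $X_1,\ldots,X_m$ of $V_1$ is regarded as a family of left-invariant vector fields. The corresponding coordinates $x_1,\ldots,x_m$ are $1$-Lipschitz homomorphisms, and $X_ix_j=\delta_{ij}$. The horizontal gradient is $\nabla F=\sum_i(X_iF)X_i$. A \emph{vertical hyperplane} and a \emph{vertical half-space} are sets of the form $\{x_1=c\}$ and $\{x_1<c\}$, for some choice of the basis. A hypersurface is \emph{non-characteristic} if it is nowhere tangent to all of $X_1,\ldots,X_m$. Set
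\[
\W=\{x_1=0\},\qquad H=\{x_1<0\},\qquad \pi(p)=p\cdot\exp(-x_1(p)X_1)\in\W.
\]
An \emph{entire, smooth intrinsic graph} along $X_1$ is a set $\{w\cdot\exp(\varphi(w)X_1):w\in\W\}$ with $\varphi\in C^\infty(\W)$. If $\nu=\sum_i\nu_iX_i$ is its horizontal unit normal, its \emph{slope} is $\sup\sqrt{1-\nu_1^2}/|\nu_1|$. By the implicit function theorem, $\{F=0\}$ is such a graph whenever $F$ is smooth, $X_1F>0$, and $F$ tends to $\pm\infty$ along every integral curve of $X_1$. The next fact is known (cf. \cite{LNPV,PSV}).

\begin{proposition}\label{prop_generate}
If no bracket form has rank two, then $X_2,\ldots,X_m$ generate the Lie algebra of $\W$.
\end{proposition}
\begin{proof}
Let $V$ be their span. A bracket form vanishing on $V\times V$ would have rank two, so $[V,V]=V_2$. The algebra generated by $V$ thus contains $[X_1,V]$. Hence it is an ideal, and the quotient is spanned by $X_1$.
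\end{proof}
In this case $\W$ is a Carnot group of homogeneous dimension $q$. Its sub-Laplacian $\Delta_\W=\sum_{i\geq2}X_i^2$ is hypoelliptic, and we call \emph{harmonic} the solutions of $\Delta_\W v=0$.

\subsection{Perimeter minimizers}
If $E$ has locally finite perimeter, its perimeter measure $\mu_E$ and its outer horizontal unit normal $\nu_E$ are defined by $\int_E\divv A=\int\langle A,\nu_E\rangle\,d\mu_E$ for compactly supported horizontal fields $A$. We say that $E$ is a \emph{perimeter minimizer} in $U$ if $\mu_E(U')\leq\mu_{E'}(U')$ whenever $U'$ is open and $E\triangle E'\Subset U'\Subset U$. It is \emph{global} if $U=\G$. The complement of a minimizer is a minimizer. We always choose the representative for which $\partial E\cap U$ is the support of $\mu_E$ in $U$. We use the following facts.
\begin{itemize}
\item[(M1)] \cite[Theorem 4.2, Lemma 5.1]{KKLS} If $p\in\partial E$ and $B_{2r}(p)\subseteq U$, then $B_r(p)\cap E$ and $B_r(p)\setminus E$ have measure at least $C^{-1}r^Q$, and $C^{-1}r^q\leq\mu_E(B_r(p))\leq Cr^q$. Here $C$ depends only on $\G$.
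\item[(M2)] \cite[Lemma 3.2]{KKLS} If $g$ has locally bounded horizontal variation and $g-\one_E$ has compact support in $U'\Subset U$, then $\mu_E(U')\leq|\nabla g|(U')$.
\item[(M3)] By (M1) and the compactness theorem of \cite{GN}, every sequence of minimizers $E_j$ in $U$ has a subsequence converging in $L^1_{\rm loc}(U)$ to a set $E$. By (M1), a point of $U$ is a limit of points of $\partial E_j$ exactly when each of its neighborhoods meets both $E$ and its complement in positive measure.
\end{itemize}
A \emph{blow-up} of $E$ at $p\in\partial E$ is an $L^1_{\rm loc}$-limit of $\delta_{1/r_j}(p^{-1}E)$ with $r_j\to0$. A \emph{blow-down} is such a limit with $r_j\to\infty$.

For a horizontal unit vector $\nu$ and a smooth function $F$ with $\nabla F\neq0$, set
\[
\Delta_\nu F=\sum_{i,j=1}^m(\delta_{ij}-\nu_i\nu_j)X_iX_jF,\qquad \nu_F=\frac{\nabla F}{|\nabla F|},\qquad \M F=\Delta_{\nu_F}F=|\nabla F|\divv\nu_F.
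\]
We recall the calibration argument (cf. \cite{BSV}), allowing for a small singular set.

\begin{proposition}\label{prop_calibration}
Let $E$ have locally finite perimeter, and let $N$ be closed with $\mu_E(N)=0$. Let $\nu$ be a smooth, divergence-free, horizontal unit field on $\G\setminus N$ with $\nu=\nu_E$ $\mu_E$-a.e. Assume that there are smooth functions $\theta_j:\G\to[0,1]$, vanishing near $N$, such that $\theta_j\to1$ on $\G\setminus N$ and $\nabla\theta_j\to0$ in $L^1_{\rm loc}$. Then $E$ is a global perimeter minimizer. In particular, so is $\{F<0\}$ if $F$ is smooth, $\nabla F\neq0$ and $\M F=0$ on $\G$.
\end{proposition}
\begin{proof}
Let $E\triangle E'\Subset U'$, and let $\chi\in C_c^\infty(U';[0,1])$ equal $1$ near the closure of $E\triangle E'$. Then
\[
\int\chi\theta_j\,d\mu_E-\int\chi\theta_j\langle\nu,\nu_{E'}\rangle\,d\mu_{E'}=\int(\one_E-\one_{E'})\langle\nabla\theta_j,\nu\rangle\longrightarrow0.
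\]
Hence $\int\chi\,d\mu_E\leq\int\chi\,d\mu_{E'}$. The two measures agree on $\{\chi<1\}$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop_touch}
Let $E$ be a perimeter minimizer near $p\in\partial E$. Let $F$ be smooth near $p$, with $\nabla F(p)\neq0$. If $F|_{\partial E}$ has a local maximum at $p$, then $\M F(p)\leq0$.
\end{proposition}
\begin{proof}
Assume $\M F(p)>0$, and subtract $F(p)+|\cdot-p|^4$ from $F$. We can then choose a small neighborhood $O$ of $p$ such that $\divv\nu_F>0$ on $\overline O$, and such that $\overline O\cap\{F\geq0\}\setminus\{p\}$ is connected and misses $\partial E$. After passing to the complement if necessary, this set misses $\overline E$. Thus $F\leq-2\delta$ on $\overline E\cap\partial O$ for some $\delta>0$. Let $\theta:\rr\to[0,1]$ be smooth, non-decreasing and positive exactly on $(-\delta,\infty)$. Set $g=(1-\theta(F)\one_O)\one_E$. By (M1), $E\cap O\cap\{F>-\delta\}$ has positive measure, whence
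\[
\int_{E\cap O}\theta'(F)|\nabla F|=\int_O\theta(F)\langle\nu_F,\nu_E\rangle\,d\mu_E-\int_{E\cap O}\theta(F)\divv\nu_F<\int_O\theta(F)\,d\mu_E.
\]
By the product rule, $|\nabla g|(O)<\mu_E(O)$. This contradicts (M2).
\end{proof}

\subsection{Coordinates adapted to a bracket form}\label{sec_coord}
Let $\omega_\xi$ have weights $a_1,\ldots,a_n$. There is an orthonormal basis $X_1,\ldots,X_n,Y_1,\ldots,Y_n,Z_1,\ldots,Z_l$ of $V_1$ in which the only non-zero entries of $\omega_\xi$ are $\omega_\xi(X_i,Y_i)=-\omega_\xi(Y_i,X_i)=a_i$. Let $x,y,z$ be the corresponding coordinates, and let $t$ be $\xi$ applied to the $V_2$-component. The Baker--Campbell--Hausdorff formula gives $X_it=-a_iy_i/2$, $Y_it=a_ix_i/2$ and $Z_it=0$. Hence $\tau=t+\frac12\sum_ia_ix_iy_i$ satisfies
\begin{equation}\label{eq_tau}
X_i\tau=0,\qquad Y_i\tau=a_ix_i,\qquad Z_i\tau=0.
\end{equation}
In particular, for $F=u(x)-\tau$,
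\begin{equation}\label{eq_reduction}
\nabla F=\sum_{i=1}^n(u_iX_i-a_ix_iY_i),\qquad \divv\nu_F=\divv\left(\frac{Du}{\sqrt{|Du|^2+\sum_ia_i^2x_i^2}}\right).
\end{equation}

\section{Proof of the main results}
Up to the end of \Cref{sec_proof_reg}, $\G$ is as in \Cref{thm_reg}. Constants may depend on $\G$ and on the basis $X_1,\ldots,X_m$.

\subsection{Flat minimizers}
We first show that a small excess forces a small height.

\begin{proposition}\label{prop_height}
For every $\sigma>0$ there exists $\Lambda>1$ with the following property. If $E$ is a perimeter minimizer in $B_{2\Lambda r}(p)$, $p\in\partial E$, and
\[
\int_{B_{\Lambda r}(p)}\big(1-\langle\nu_E,X_1\rangle\big)\,d\mu_E\leq\frac{r^q}{\Lambda},
\]
then $|x_1-x_1(p)|\leq\sigma r$ on $\partial E\cap\overline B_r(p)$.
\end{proposition}
\begin{proof}
We may assume $p=0$ and $r=1$. Let $E_j$ be counterexamples with $\Lambda=j$, converging to $E$ in $L^1_{\rm loc}(\G)$. By (M1) and the Cauchy--Schwarz inequality, the integral of $|\nu_{E_j}-X_1|$ with respect to $\mu_{E_j}$ tends to $0$ on compact sets. Hence $X_1\one_E\leq0$ and $X_i\one_E=0$ for $i\geq2$, in the sense of distributions. By \Cref{prop_generate}, $\one_E$ is a non-increasing function of $x_1$. By (M3) at the origin, $E=H$. Again by (M3), $x_1\to0$ uniformly on $\partial E_j\cap\overline B_1$, a contradiction.
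\end{proof}

\begin{proposition}\label{prop_cone}
Let $E_j$ be perimeter minimizers in $B_1$ such that $0\in\partial E_j$ and $h_j=\sup_{\partial E_j\cap B_1}|x_1|\to0$. Then every point of $\W\cap B_1$ is a limit of points of $\partial E_j$. Moreover, for $\sigma>0$ and $r<1$, the compact sets
\[
\Sigma_j=\big\{p\in\partial E_j\cap\overline B_r\,:\,|x_1(p')-x_1(p)|\leq\sigma d(p,p')\text{ for all }p'\in\partial E_j\cap B_1\big\}
\]
satisfy $\mu_{E_j}(\overline B_r\setminus\Sigma_j)\to0$.
\end{proposition}
\begin{proof}
The sets $B_1\cap\{\pm x_1>0\}$ are connected, as one sees using dilations. Every limit point of $\one_{E_j}$ is constant on each of them, and the two constants differ by (M3) at the origin. After replacing some $E_j$ with their complements, we thus have $E_j\to H$ in $L^1(B_1)$. The first claim follows from (M3).

Let $\chi\in C_c^\infty(B_1;[0,1])$. By (M2), applied to $\chi\one_H+(1-\chi)\one_{E_j}$,
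\[
\int\chi\,d\mu_{E_j}\leq\int\chi\,d\mu_H+\int_{E_j\triangle H}|\nabla\chi|.
\]
On the other hand, $\int\chi\langle\nu_{E_j},X_1\rangle\,d\mu_{E_j}=\int_{E_j}X_1\chi$ and $\int\chi\,d\mu_H=\int_HX_1\chi$. Therefore
\begin{equation}\label{eq_excess}
\int\chi\big(1-\langle\nu_{E_j},X_1\rangle\big)\,d\mu_{E_j}\leq2\int_{E_j\triangle H}|\nabla\chi|\longrightarrow0.
\end{equation}
Take $\chi=1$ near $\overline B_r$. For $p\in(\partial E_j\cap\overline B_r)\setminus\Sigma_j$, choose $p'$ violating the inequality, and set $\varrho_p=d(p,p')\leq2h_j/\sigma$. For large $j$, \Cref{prop_height} shows that the integral of $1-\langle\nu_{E_j},X_1\rangle$ over $B_{\Lambda\varrho_p}(p)$ exceeds $\varrho_p^q/\Lambda$. By the Vitali covering lemma and (M1), $\mu_{E_j}(\overline B_r\setminus\Sigma_j)$ is at most $C\Lambda^{q+1}$ times the left-hand side of \eqref{eq_excess}.
\end{proof}

\subsection{Harmonic approximation}
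The following is the key step.

\begin{proposition}\label{prop_compact}
Let $E_j$ be perimeter minimizers in $B_1$ with $0\in\partial E_j$. Let $\eps_j\to0^+$, and let $f_j$ be smooth functions converging to $x_1$ in $C^2(\overline B_1)$. Assume that
\[
\sup_{\partial E_j\cap B_1}|f_j|\leq\eps_j,\qquad \sup_{\partial E_j\cap B_1}|\M f_j|=o(\eps_j).
\]
Then there is a harmonic function $v:\W\cap B_1\to[-1,1]$ such that, along a subsequence, $f_j(p_j)/\eps_j\to v(p)$ whenever $p_j\in\partial E_j$ and $p_j\to p\in B_1$.
\end{proposition}
\begin{proof}
Set $v_j=f_j/\eps_j$ and $\mu_j=\mu_{E_j}$. \Cref{prop_cone} applies to $E_j$. Along a subsequence, the graphs of $v_j|_{\partial E_j\cap B_1}$ converge in the sense of Kuratowski to a relatively closed set $\mathcal G\subseteq B_1\times[-1,1]$, which projects onto $\W\cap B_1$. Passing to further subsequences does not change $\mathcal G$. Since $X_iX_kx_1=0$, the second horizontal derivatives of $f_j$ tend to $0$ uniformly. Hence, uniformly on $\partial E_j\cap B_1$,
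\begin{equation}\label{eq_perturb}
\Delta_\nu f_j=o(\eps_j)\qquad\text{whenever }|\nu-\nu_{f_j}|=O(\eps_j).
\end{equation}

\step{1} We construct a strictly subharmonic kernel. The heat kernel of $\Delta_\W$ has the form $k_t=t^{-q/2}k_1\circ\delta_{1/\sqrt t}$, where $k_1\geq0$ is a Schwartz function with $k_1(0)>0$ \cite[Chapter 1]{FS}. The function $\Gamma_0=\int_0^\infty t^{-1/4}k_t\,dt$ is smooth and positive on $\W\setminus\{0\}$, and homogeneous of degree $\frac32-q$. Integrating by parts in $t$,
\[
\Delta_\W\Gamma_0=\frac14\int_0^\infty t^{-5/4}k_t\,dt>0\qquad\text{on }\W\setminus\{0\}.
\]
Set $\Gamma=\Gamma_0\circ\pi$, and note that $\Delta_{X_1}\Gamma=\Delta_\W\Gamma_0$ on $\W\setminus\{0\}$. By homogeneity and compactness, there is $\sigma\in(0,1)$ with the following property. If $p\neq0$, $|x_1(p)|\leq\sigma\|p\|$ and $|\nu-X_1|\leq\sigma$, then $\Gamma$ is smooth near $p$ and
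\begin{equation}\label{eq_kernel}
C^{-1}\|p\|^{\frac32-q}\leq\Gamma(p)\leq C\|p\|^{\frac32-q},\qquad|\nabla\Gamma(p)|\leq C\|p\|^{\frac12-q},\qquad\Delta_\nu\Gamma(p)\geq C^{-1}\|p\|^{-\frac12-q}.
\end{equation}

\step{2} We show that $\mathcal G$ is the graph of a continuous function. Fix $w\in\W\cap B_1$. Let $R\geq3$ be a constant to be chosen, and let $B_{4Rr}(w)\subseteq B_1$. Let $M_+$ and $M_-$ be the largest and the smallest value taken by $\mathcal G$ over $\overline B_{Rr}(w)$, and assume $M_+>M_-$.

Let $\Sigma_j$ be given by \Cref{prop_cone}, for the above $\sigma$ and a ball containing $\overline B_r(w)$. By (M1), $\mu_j(\Sigma_j\cap\overline B_r(w))\geq C^{-1}r^q$ for large $j$. Hence one of the two sets
\[
\Sigma_j\cap\overline B_r(w)\cap\big\{\pm\big(2v_j-M_+-M_-\big)\leq0\big\}
\]
has measure at least $C^{-1}r^q/2$ along a subsequence. Call it $A_j$. We treat the sign $+$; for the other one, use $-f_j$ and $\Delta_{-\nu}=\Delta_\nu$. Define
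\[
U_j(p)=r^{-\frac32}\int_{A_j}\Gamma(a^{-1}p)\,d\mu_j(a).
\]
Let $p\in\partial E_j\cap\overline B_{Rr}(w)$. By the definition of $\Sigma_j$, the estimates \eqref{eq_kernel} hold at $a^{-1}p$ for every $a\in A_j\setminus\{p\}$. Moreover, $\mu_j(A_j\cap B_\varrho(p))\leq C\min\{\varrho,r\}^q$ for every $\varrho>0$. Summing over dyadic annuli, we see that $U_j$ is continuous on $\partial E_j\cap\overline B_{Rr}(w)$, and that on this set
\[
0\leq U_j\leq C_1,\qquad U_j\geq c_1\ \text{ on }\overline B_r(w),\qquad U_j\leq C(R-1)^{\frac32-q}\ \text{ on }\partial B_{Rr}(w).
\]
The positive constants do not depend on $w,r,R,j$. We fix $R$ so that the last bound is at most $c_1/2$. If in addition $p\notin A_j$, then $U_j$ is smooth in a neighborhood of $p$ in $\G$, and \eqref{eq_kernel} gives
\begin{equation}\label{eq_potential}
|\nabla U_j(p)|\leq Cr^{-1},\qquad\Delta_\nu U_j(p)\geq C^{-1}r^{-2}\quad\text{if }|\nu-X_1|\leq\sigma.
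\end{equation}
Set $\lambda=(M_+-M_-)/(4C_1)$, and let $p_j$ maximize $v_j+\lambda U_j$ over $\partial E_j\cap\overline B_{Rr}(w)$. Suppose that $p_j\in B_{Rr}(w)\setminus A_j$. Then $F_j=f_j+\lambda\eps_jU_j$ has a local maximum on $\partial E_j$ at $p_j$. By \eqref{eq_potential} and \eqref{eq_perturb},
\[
\M F_j(p_j)\geq C^{-1}\lambda\eps_jr^{-2}-o(\eps_j),
\]
which contradicts \Cref{prop_touch} for large $j$. So either $p_j\in A_j$, and the maximum is at most $M_+$, or $p_j\in\partial B_{Rr}(w)$, and the maximum is at most $M_++\lambda c_1/2+o(1)$. In both cases,
\[
v_j\leq M_+-\frac{c_1}{8C_1}(M_+-M_-)+o(1)\qquad\text{on }\partial E_j\cap\overline B_r(w).
\]
Thus the oscillation of $\mathcal G$ over $\overline B_{r/2}(w)$ is at most $1-c_1/(8C_1)$ times its oscillation over $\overline B_{Rr}(w)$. Iterating, we conclude that $\mathcal G$ is the graph of a continuous function $v$.

\step{3} We show that $v$ is harmonic. The open sets on which the Dirichlet problem for $\Delta_\W$ is solvable for all continuous data form a basis of the topology of $\W$ \cite{Bony}. Let $O\Subset\W\cap B_1$ be one of them, and let $\tilde v$ be the solution with boundary values $v$. Suppose that $v>\tilde v$ somewhere, and set $\phi=\tilde v-\delta x_2^2$. For small $\delta>0$ there is an open set $O'\Subset O$ such that $\max_{\overline{O'}}(v-\phi)>\max_{\partial O'}(v-\phi)$. For large $j$, the function $F_j=f_j-\eps_j\phi\circ\pi$ then has a local maximum on $\partial E_j\cap B_1$ at a point $p_j\in\pi^{-1}(O')$. Since $x_1(p_j)\to0$ and $\Delta_\W\phi=-2\delta$, \eqref{eq_perturb} gives $\M F_j(p_j)=2\delta\eps_j+o(\eps_j)$. This contradicts \Cref{prop_touch}. Hence $v\leq\tilde v$, and by symmetry $v=\tilde v$.
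\end{proof}

\subsection{Improvement of flatness}
Degrees of polynomials are understood with respect to the dilations. Let $\mathcal P_k$ be the space of polynomials on $\W$ of degree at most $k$ which vanish at $0$. For $P\in\mathcal P_k$, let $|P|$ be the sum of the absolute values of its coefficients, and set
\[
f_P=x_1-P\circ\pi,\qquad P_r=r^{-1}P\circ\delta_r.
\]
Then $X_1f_P=1$, $f_{P_r}=r^{-1}f_P\circ\delta_r$, and $|P_r|\leq|P|\leq r^{1-k}|P_r|$ for $r\leq1$.

\begin{proposition}\label{prop_expansion}
For every $k\geq1$ there exist $\eta_k,C_k>0$ with the following property. Let $E$ be a perimeter minimizer in $B_1$ such that $0\in\partial E$ and $|x_1|\leq\eta_k$ on $\partial E\cap B_1$. Then there is $P\in\mathcal P_k$ with $|P|\leq1$ and
\[
|f_P(p)|\leq C_k\|p\|^{k+\frac12}\qquad\text{for every }p\in\partial E\cap B_1.
\]
\end{proposition}
\begin{proof}
\step{1} We introduce approximate solutions. For $w\in\W$, set
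\[
\mathcal H_P(w)=\M f_P\big(w\cdot\exp(P(w)X_1)\big),\qquad\text{so that}\qquad\mathcal H_{P_r}=r\,\mathcal H_P\circ\delta_r.
\]
Since $\M f_P(p)$ is smooth in $(P,p)$ and vanishes for $P=0$,
\begin{equation}\label{eq_offgraph}
|\M f_P-\mathcal H_P\circ\pi|\leq C|P|\,|f_P|\qquad\text{on }B_1,\text{ for }|P|\leq1.
\end{equation}
Call $P$ \emph{admissible} if the Taylor polynomial of $\mathcal H_P$ at $0$ of degree $k-2$ vanishes. For $k=1$ there is no condition. Admissibility is preserved by $P\mapsto P_r$, and it implies $|\mathcal H_P(w)|\leq C\|w\|^{k-1}$ for $|P|\leq1$ and $\|w\|\leq2$.

The map sending $P$ to this Taylor polynomial is smooth, and its differential at $0$ is $-\Delta_\W$. This differential is onto the polynomials of degree at most $k-2$. Indeed, given such a polynomial $g$, solve $\Delta_\W\phi=g$ near $0$ by means of the fundamental solution, and take the Taylor polynomial of $\phi-\phi(0)$ of degree $k$. Hence the admissible polynomials near $0$ form a smooth manifold, whose tangent space at $0$ consists of the harmonic elements of $\mathcal P_k$. Consequently, if $P^j\to0$ are admissible, $\Pi\in\mathcal P_k$ is harmonic and $\eps_j\to0$, there are admissible polynomials of the form
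\begin{equation}\label{eq_correct}
P^j+\eps_j\Pi+o(\eps_j).
\end{equation}

\step{2} By hypoellipticity, there is $C_0$ with the following property. If $v:\W\cap B_1\to[-1,1]$ is harmonic and $v(0)=0$, its Taylor polynomial $\Pi$ of degree $k$ is harmonic, $|\Pi|\leq C_0-1$, and $|v(w)-\Pi(w)|\leq C_0\|w\|^{k+1}$ for $\|w\|\leq\frac12$. Fix $\rho\in(0,\frac12)$ with $C_0\rho^{1/2}\leq\frac12$.

We claim that there is $r_0\in(0,1)$ for which the following holds. Let $r\leq r_0$, and let $P$ be admissible with $|P|\leq r_0$. Let $E$ be a minimizer in $B_r$ such that $0\in\partial E$ and $|f_P|\leq r^{k+1/2}$ on $\partial E\cap B_r$. Then some admissible $P'$ satisfies
\begin{equation}\label{eq_improve}
|(P'-P)_r|\leq C_0r^{k-\frac12},\qquad|f_{P'}|\leq(\rho r)^{k+\frac12}\quad\text{on }\partial E\cap B_{\rho r}.
\end{equation}
Otherwise, take counterexamples with $r_j\to0$ and $|P|\to0$, and dilate them by $1/r_j$. We obtain minimizers $E_j$ in $B_1$ and admissible polynomials $P^j\to0$ such that, on $\partial E_j\cap B_1$,
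\[
|f_{P^j}|\leq\eps_j:=r_j^{k-\frac12},\qquad|\M f_{P^j}|\leq Cr_j^k+C|P^j|\eps_j=o(\eps_j).
\]
Here we used \eqref{eq_offgraph} and the scaling of $\mathcal H_P$. Let $v$ be given by \Cref{prop_compact}. Then $v(0)=0$. Let $\Pi$ be its Taylor polynomial, and let $\tilde P^j$ be as in \eqref{eq_correct}. For large $j$ we have $|\tilde P^j-P^j|\leq C_0\eps_j$ and
\[
|f_{\tilde P^j}|\leq\eps_j\big(C_0\rho^{k+1}+o(1)\big)\leq\eps_j\rho^{k+\frac12}\qquad\text{on }\partial E_j\cap B_\rho.
\]
Scaling back gives \eqref{eq_improve}, a contradiction.

\step{3} Choose $r_1\leq r_0$ such that $C_0\sum_{i\geq0}(\rho^ir_1)^{1/2}\leq r_0$, and set $\eta_k=r_1^{k+1/2}$. Since \eqref{eq_improve} implies $|P'-P|\leq C_0r^{1/2}$, we can apply Step 2 at all the scales $\rho^ir_1$, starting from $P^0=0$. The resulting polynomials $P^i$ converge to some $P$ with $|P|\leq r_0$. By \eqref{eq_improve}, each coefficient of degree $e\leq k$ of $P-P^i$ is at most $C(\rho^ir_1)^{k+1/2-e}$ in absolute value. Hence $|f_P|\leq C(\rho^ir_1)^{k+1/2}$ on $\partial E\cap B_{\rho^ir_1}$ for every $i$, and the claim follows.
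\end{proof}

\subsection{Proof of \Cref{thm_reg}}\label{sec_proof_reg}
After a translation and a choice of basis, the base point is $0$ and the limit half-space is $H$.

We begin with (2). By (M3), there are $r_j\to\infty$ such that $|x_1|\leq\eta_1r_j$ on $\partial E\cap B_{r_j}$. \Cref{prop_expansion} with $k=1$ gives linear functions $P^j$ of $x_2,\ldots,x_m$ such that $|P^j|\leq1$ and
\begin{equation}\label{eq_liouville}
|x_1(p)-P^j(p)|\leq Cr_j^{-\frac12}\|p\|^{\frac32}\qquad\text{on }\partial E\cap B_{r_j}.
\end{equation}
In the limit, $\partial E$ lies in a vertical hyperplane. Hence $E$ is a vertical half-space.

To prove (1), fix an integer $N\geq1$ and set $k=s(N+1)$. After a dilation, $E$ is a minimizer in $B_2$, and it is as close to $H$ as we wish. In particular, $|x_1|\leq\eta_k/2$ on $\partial E\cap B_2$. For $p\in\partial E\cap B_{1/2}$, apply \Cref{prop_expansion} to $p^{-1}E$, and call $P$ the resulting polynomial. The polynomial $p'\mapsto f_P(p^{-1}p')$ has $X_1$-derivative $1$. So it equals $x_1-\varphi_p\circ\pi$, where $\varphi_p$ is a polynomial on $\W$ whose degree and coefficients are bounded independently of $p$. Writing $w=\pi(p)$ and $w'=\pi(p')$, we get
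\begin{equation}\label{eq_whitney}
|x_1(p')-\varphi_p(w')|\leq Cd(p,p')^{k+\frac12}\qquad\text{for all }p,p'\in\partial E\cap B_{1/2}.
\end{equation}
In particular $x_1(p)=\varphi_p(w)$, whence
\[
d(p,p')^s\leq C|w-w'|+C|x_1(p)-x_1(p')|\leq C|w-w'|+Cd(p,p')^{k+\frac12}.
\]
Since $k\geq s$, there is $d_0\in(0,1)$, independent of $E$, such that $d(p,p')^s\leq C|w-w'|$ whenever $d(p,p')\leq d_0$. Thus $\pi$ is injective on the part of $\partial E$ lying in the cylinder
\[
\big\{w\cdot\exp(tX_1)\,:\,w\in\W\cap B_{d_0/8},\ |t|\leq d_0/8\big\}.
\]
If $E$ is close enough to $H$, the bottom of the cylinder lies in $E$ and its top lies outside. So this part of $\partial E$ is the intrinsic graph of a function $\varphi$ on $\W\cap B_{d_0/8}$. By \eqref{eq_whitney},
\[
|\varphi(w')-\varphi_p(w')|\leq C|w'-w|^{N+1}.
\]
Hence $\varphi$ is approximated at every point by a polynomial of Euclidean degree $N$, with a uniform error $C|w'-w|^{N+1}$. By Campanato's theorem \cite{Campanato}, $\varphi$ is of class $C^N$. As $X_1$ is transversal to its graph, $\partial E$ is non-characteristic near $0$.

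The case $N=1$ shows that $E$ has a vertical half-space as a blow-up at every point of $\partial E$ near $0$. Repeating the argument at each such point, for every $N$, we conclude that $\partial E$ is of class $C^\infty$ near $0$. Finally, by \cite[Theorem 1.2]{AKL}, a set of locally finite perimeter in a Carnot group has a vertical half-space among its blow-ups at $\mu_E$-almost every point. This proves the last assertion in (1).\qed

\subsection{The regularized Dirichlet problem}
We now turn to \Cref{thm_pde}, and fix $n\geq2$. Let $D_\rho\subseteq\rr^n$ be the Euclidean ball centered at $0$, and let $D_\rho^+=D_\rho\cap\{x_1>0\}$. Write $x=(x_1,x')$, and let $D',\Delta'$ act on $x'$. For $\eps\in[0,1]$ and $a_i\geq0$, set
\[
A=\operatorname{diag}(a_1^2,\ldots,a_n^2),\qquad\Om=\eps^2+\langle Ax,x\rangle,\qquad W^2=|Du|^2+\Om,
\]
\[
\N^\eps u=W^3\divv\left(\frac{Du}{W}\right)=W^2\Delta u-\langle D^2u\,Du,Du\rangle-\langle Ax,Du\rangle.
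\]
The operator $\N^\eps$ is elliptic where $\Om>0$. It satisfies the comparison principle \cite[Theorem 10.1]{GT} on bounded domains on which $\Om>0$. The equation $\N^0u=0$ is invariant under $u\mapsto\rho^{-2}u(\rho\,\cdot)$. The linearization of $\N^\eps$ at $u$ is
\[
\LL\phi=W^2\Delta\phi-\langle D^2\phi\,Du,Du\rangle+\langle2\Delta u\,Du-2D^2u\,Du-Ax,D\phi\rangle.
\]
If $\N^\eps u=0$, direct differentiation gives
\begin{equation}\label{eq_lin}
\begin{gathered}
\LL u_i=a_i^2(u_i-2x_i\Delta u),\qquad\LL x_i=2u_i\Delta u-2\langle Du,Du_i\rangle-a_i^2x_i,\\
\LL u=2|Du|^2\Delta u-2\langle D^2u\,Du,Du\rangle.
\end{gathered}
\end{equation}

\begin{proposition}\label{prop_dirichlet}
For $\eps,K\in(0,1]$, the problem
\begin{equation}\label{eq_dirichlet}
\N^\eps u=0\quad\text{on }D_1,\qquad u=Kx_1\quad\text{on }\partial D_1
\end{equation}
has a unique solution $u\in C^\infty(\overline D_1)$. It is odd in $x_1$, and $0<u\leq Kx_1$ on $D_1^+$. Moreover, $|Du|$ is bounded in terms of $\max_ia_i$ only, and
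\begin{equation}\label{eq_gradmax}
\sup_{D_\rho}W\leq\max_{\partial D_\rho}W\qquad\text{for every }\rho\leq1.
\end{equation}
\end{proposition}
\begin{proof}
Let $u$ be a smooth solution. The matrix $\mathbf a=W^2I-Du\otimes Du$ satisfies $\mathbf a\geq\Om I\geq a_i^2x_i^2I$. By \eqref{eq_lin},
\[
\tfrac12\LL(u_i^2+a_i^2x_i^2)=\langle\mathbf aDu_i,Du_i\rangle-2a_i^2x_i\langle Du,Du_i\rangle+a_i^2(W^2-a_i^2x_i^2)\geq a_i^2|x_iDu_i-Du|^2.
\]
Hence $\LL W^2\geq0$, and \eqref{eq_gradmax} follows. Let $\bar a=\max_ia_i$ and $b_\pm=Kx_1\pm\bar a(1-|x|^2)$. Since $|Ax|\leq\bar a\sqrt\Om$,
\[
\pm\N^\eps b_\pm\leq-2\bar a\big((n-1)|Db_\pm|^2+n\Om\big)+\bar a\sqrt\Om\,|Db_\pm|\leq0.
\]
Thus $b_-\leq u\leq b_+$, and $|Du|\leq K+2\bar a$ on $\partial D_1$. By \eqref{eq_gradmax}, this bounds $u$ in $C^1(\overline D_1)$. Existence follows from the method of continuity in $K$, starting at $K=0$, together with the H\"older gradient estimates and Schauder theory \cite[Chapters 13 and 17]{GT}. Uniqueness follows by comparison, and implies oddness. Finally, $\N^\eps0=0$ and $\N^\eps(Kx_1)\leq0$ on $D_1^+$. Comparison and the strong maximum principle give $0<u\leq Kx_1$ there.
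\end{proof}

\subsection{Monotonicity in the first variable}
The quantity $x_1u_1-u$ was used in \cite{GV} for equal weights. Their argument starts from the rotations mixing $x_1$ with $x'$, which are not symmetries here. We argue instead by continuity in $a_1$.

\begin{proposition}\label{prop_monotone}
If $a_2=\cdots=a_n=b>0$, the solution to \eqref{eq_dirichlet} satisfies $x_1u_1\geq u$ on $D_1^+$.
\end{proposition}
\begin{proof}
By uniqueness, $u$ depends only on $x_1$ and $r=|x'|$. Set $v=x_1u_1-u$. Since $u\leq Kx_1$ on $D_1^+$, on the spherical part of $\partial D_1^+$ we have $Du=Ke_1+\gamma(x)x$ with $\gamma\geq0$. Hence $u_r\geq0$ and $v\geq0$ there. Both functions vanish on $\{x_1=0\}$, and $u_r$ vanishes on $\{r=0\}$. In the first two steps, we assume that $a_1>0$ and that $u_1>0$ on $\overline D_1$.

\step{1} We show that $u_r\geq0$ on $D_1^+$. For $r>0$, differentiation gives
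\[
\LL u_r=b^2(u_r-2r\Delta u)+(n-2)W^2\frac{u_r}{r^2},\qquad\LL r=(n-2)\frac{W^2}{r}+2u_r\Delta u-2(u_1u_{1r}+u_ru_{rr})-b^2r.
\]
Let $g=r+\delta$, where $0<\delta<\eps^2/b^2$. Suppose that $u_r/g$ has a negative minimum $-\beta$. It is attained at an interior point with $r>0$. There $u_r+\beta g$ attains its minimum value $0$, so that $u_r=-\beta g$, $u_{1r}=0$ and $u_{rr}=-\beta$. Since $g\geq r$,
\[
0\leq\LL(u_r+\beta g)\leq-2(b^2r+\beta^2g)(\Delta u+\beta).
\]
On the other hand, $u_{11}=\Delta u-u_{rr}-(n-2)u_r/r\geq\Delta u+\beta$, and the equation reads
\[
W^2\Delta u=u_1^2u_{11}-\beta u_r^2+a_1^2x_1u_1-\beta b^2rg.
\]
Therefore
\[
(W^2-u_1^2)(\Delta u+\beta)\geq\beta(W^2-u_r^2-b^2rg)\geq\beta(\eps^2-b^2\delta)>0,
\]
a contradiction.

\step{2} We show that $v\geq0$ on $D_1^+$. Set
\[
J=|D'u|^2\Delta'u-\langle D'^2u\,D'u,D'u\rangle.
\]
Then $J=(n-2)u_r^3/r$ for $r>0$ and $J=0$ for $r=0$, so that $J\geq0$ by Step 1. By \eqref{eq_lin},
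\[
\LL v=2\Om u_{11}-2a_1^2x_1^2\Delta u-2J.
\]
At an interior minimum point of $v$, we have $u_{11}=0$ and $x_1D'u_1=D'u$. There the equation becomes
\[
(u_1^2+\Om)\Delta u+J=\langle Ax,Du\rangle+\frac{2u_1u_r^2}{x_1}=:I,
\]
and $I>0$ by Step 1. With $\theta=a_1^2x_1^2/(u_1^2+\Om)\in(0,1)$, we get $\LL v=-2\theta I-2(1-\theta)J<0$. This is impossible, so the minimum of $v$ is attained on the boundary.

\step{3} Let $a_1$ vary in $[0,\infty)$. By uniqueness and the a priori estimates, $u$ depends continuously on $a_1$ in $C^1(\overline D_1)$. The set of parameters for which $u_1>0$ on $\overline D_1$ is open. It contains $0$, where $u=Kx_1$ and $v=0$. By Step 2, $v\geq0$ on $D_1^+$ for all parameters in its closure. For these parameters, $u_1\geq u/x_1>0$ on $\overline D_1\cap\{x_1>0\}$. Moreover, $u_1>0$ on $D_1\cap\{x_1=0\}$ by the Hopf lemma, and $u_1=K$ on $\partial D_1\cap\{x_1=0\}$. Since $u_1$ is even in $x_1$, the set is closed. Hence it is $[0,\infty)$, and the claim follows.
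\end{proof}

\subsection{Growth at the origin}
From now on, all the $a_i$ are positive.

\begin{proposition}\label{prop_origin}
Let $u\in C(D_R)\cap C^\infty(D_R\setminus\{0\})$ solve $\N^0u=0$ on $D_R\setminus\{0\}$. Assume that $u$ is odd in $x_1$, non-negative on $D_R^+$, and not identically zero. Then
\[
c(\rho):=\inf_{D_\rho^+}\frac{u}{x_1^2}\longrightarrow\infty\qquad\text{as }\rho\to0.
\]
\end{proposition}
\begin{proof}
By the strong maximum principle and the Hopf lemma, $u>0$ on $D_R^+$ and $u_1>0$ on $\{x_1=0\}\cap D_R\setminus\{0\}$. Moreover,
\begin{equation}\label{eq_parabola}
\N^0(cx_1^2)=2c\sum_{i\geq2}a_i^2x_i^2\geq0\qquad\text{for }c\geq0.
\end{equation}
By comparison, $c(\rho)$ equals the infimum of $u/x_1^2$ over $\partial D_\rho\cap\{x_1>0\}$, which is positive. Since $c(\rho)$ is non-increasing, it suffices to exclude that it stays in a compact interval $[c_1,c_2]\subseteq(0,\infty)$ as $\rho\to0$.

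On the half-annulus $\mathcal A=\{\frac14\leq|x|\leq1,\ x_1\geq0\}$, consider
\[
g(x)=x_1^2\,\chi(|x|)\,e^{M|x'|^2},\qquad\chi(t)=\big(t-\tfrac14\big)^2(1-t)^2.
\]
Then $g=0$ on $\partial\mathcal A$. Let $\LL$ be the linearization at $cx_1^2$. On the segment $\mathcal A\cap\{x'=0\}$,
\[
\LL g=a_1^2\big(x_1^4\chi''+3x_1^3\chi'\big)+(n-1)(4c^2+a_1^2)\,x_1^2\big(x_1\chi'+2Mx_1^2\chi\big).
\]
At the endpoints, $\chi'=0$ and $\chi''>0$. Hence we can fix $M$ so large that $\LL g>0$ on the whole segment, for every $c\in[c_1,c_2]$. Away from the segment, \eqref{eq_parabola} is strict. Since
\[
\N^0(cx_1^2+\delta g)=\N^0(cx_1^2)+\delta\LL g+O(\delta^2),
\]
there is $\delta>0$ such that $\N^0(cx_1^2+\delta g)\geq0$ on $\mathcal A$ for every $c\in[c_1,c_2]$. Comparing with $\rho^{-2}u(\rho\,\cdot)$ and evaluating on $\partial D_{1/2}$, we obtain $c(\rho/2)\geq c(\rho)+\delta\chi(\frac12)$ whenever $c(\rho)\in[c_1,c_2]$. So $c(\rho)$ cannot stay in this interval.
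\end{proof}

\subsection{Proof of \Cref{thm_pde}}\leavevmode

\step{1} Fix $K\in(0,1)$, and let $\eps\to0$ in \eqref{eq_dirichlet}. The solutions are uniformly Lipschitz, so the equation is uniformly elliptic away from the origin. By the interior H\"older gradient estimates and Schauder theory, a subsequence converges uniformly on $\overline D_1$, and smoothly on compact subsets of $D_1\setminus\{0\}$. The limit $u^K$ satisfies the assumptions of \Cref{prop_origin}, the bound $|u^K|\leq K|x_1|$, and \eqref{eq_gradmax} for $\rho<1$.

The continuous function $\rho\mapsto\rho^{-2}\sup_{D_\rho}|u^K|$ is at most $K/\rho$. By \Cref{prop_origin}, it tends to $\infty$ as $\rho\to0$. Let $\rho_K\leq K$ be the largest radius at which it equals $1$. The solutions $\tilde u^K=\rho_K^{-2}u^K(\rho_K\,\cdot)$ satisfy
\begin{equation}\label{eq_normalization}
\sup_{D_1}|\tilde u^K|=1,\qquad\sup_{D_\rho}|\tilde u^K|\leq\rho^2\quad\text{for }1\leq\rho\leq1/\rho_K.
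\end{equation}

\step{2} On $\rr^n\setminus\{0\}$, the equation $\N^0u=0$ says that the graph of $u$ is minimal for the Riemannian metric $\Om^{1/n}(dx^2+\Om^{-1}d\tau^2)$, for which $\partial_\tau$ is a Killing field. We can therefore use the interior gradient estimate for Killing graphs \cite[Theorem 1]{DLR}. It bounds $|Du|$ on a compact subset of $\rr^n\setminus\{0\}$ in terms of the supremum of $|u|$ on a fixed neighborhood. By \eqref{eq_normalization}, $|D\tilde u^K|$ is bounded on each sphere $\partial D_\rho$, uniformly as $K\to0$. By \eqref{eq_gradmax}, it is bounded on each ball.

A subsequence thus converges to a locally Lipschitz function $u$ on $\rr^n$, locally uniformly, and smoothly away from the origin. Since $\sup_{D_1}|u|=1$, \Cref{prop_origin} applies to $u$.

\step{3} Let $\hh$ be the Heisenberg group with orthonormal horizontal frame $X_i,Y_i$ and brackets $[X_i,Y_i]=a_iT$, in the coordinates $(x,y,\tau)$ of \Cref{sec_coord}. Its bracket forms have rank $2n\geq4$. Set $E=\{\tau>u(x)\}$ and $N=\{x=0\}$. Since $\partial E$ is a locally Lipschitz graph, $\mu_E(N)=0$. By \eqref{eq_reduction}, the field $\nu_{u-\tau}$ is smooth and divergence-free outside $N$. Let $\theta_j=\theta(jx)$, where $\theta$ vanishes near $0$ and equals $1$ outside $D_1$. Then $\nabla\theta_j=O(j^{1-n})$ in $L^1_{\rm loc}$. By \Cref{prop_calibration}, $E$ is a global perimeter minimizer.

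By \Cref{prop_origin} and oddness,
\[
\delta_{1/\rho}E=\{\tau>\rho^{-2}u(\rho x)\}\longrightarrow\{x_1<0\}\qquad\text{as }\rho\to0.
\]
By \Cref{thm_reg}, $\partial E$ is smooth and non-characteristic near the origin. Its horizontal normal there is that of the blow-up, namely $X_1$. A smooth hypersurface which is the graph of a Lipschitz function is transversal to $\partial_\tau$. Hence $u$ is smooth near $0$, and $u_1(0)>0$ by \eqref{eq_reduction}. The equation extends to the origin by continuity.

\step{4} Let $a_2=\cdots=a_n$. The inequality of \Cref{prop_monotone} is preserved by rescalings and limits. Thus $u_1\geq u/x_1>0$ on $\{x_1>0\}$, and $u/x_1$ is non-decreasing in $x_1$ there. In particular, $u\to\infty$ as $x_1\to\infty$. On $\{x_1=0\}$, we have $u_1>0$ by the Hopf lemma and Step 3. Oddness concludes the proof.\qed

\subsection{Proof of \Cref{thm_main}}\label{sec_proof_main}
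In each of the following cases, we exhibit a smooth function $F$ with $\nabla F\neq0$ and $\M F=0$, and we set $S=\{F=0\}$. Then (2) holds, and (3) follows from \Cref{prop_calibration}.

\smallskip
\noindent\textbf{Case 1.} Some bracket form is degenerate. In the coordinates of \Cref{sec_coord}, take $F=z_1-\tau$. By \eqref{eq_tau}, $\nabla F=Z_1-\sum_ia_ix_iY_i$. The coefficients of $\nu_F$ depend only on $x$, which is annihilated by $Z_1$ and by the $Y_i$. Hence $\M F=0$. Since $Z_1F=1$, $S$ is an entire intrinsic graph.

\smallskip
\noindent\textbf{Case 2.} $m=2$. Since $\G\neq\hh^1$, we have $V_3\neq0$. Let $\zeta\in V_3^*\setminus\{0\}$, and let $T$ span $V_2$. Choose an orthonormal basis $X,Y$ of $V_1$ with $\zeta([Y,T])=0$. The quotient by the ideal $\ker\zeta\oplus V_4\oplus\cdots\oplus V_s$ is the Engel group. It has coordinates in which
\[
X=\partial_x,\qquad Y=\partial_y+x\partial_t+\tfrac12x^2\partial_{t'}.
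\]
Let $F$ be the pull-back of $y+t'$. Then $XF=0$ and $YF=1+x^2/2$. So $\nu_F=Y$, and $S$ is an entire intrinsic graph of slope $0$. Sets of this kind go back to \cite{FSS}.

\smallskip
\noindent\textbf{Case 3.} $m\geq9$. As in \cite{BSV}, take $F=x_9-f(x_1,\ldots,x_8)$, where $f$ is a non-affine entire solution to the minimal surface equation \cite{BDG}. Since $X_9F=1$, $S$ is an entire intrinsic graph.

\smallskip
\noindent\textbf{Case 4.} In the remaining situations, $m=2n\in\{4,6,8\}$ and all bracket forms are non-degenerate. Fix one of them, with $a_2=\cdots=a_n$ if possible. This is automatic when $m=4$. Take $F=u(x)-\tau$, where $u$ is given by \Cref{thm_pde}. By \eqref{eq_reduction} and \eqref{eq_target}, $\nabla F\neq0$ and $\M F=0$. If $a_2=\cdots=a_n$, then $X_1F=u_1>0$ and $F\to\pm\infty$ along the integral curves of $X_1$. Hence $S$ is an entire intrinsic graph.

\smallskip
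In every case, $S$ is an entire intrinsic graph or an entire graph in the direction of the coordinate $t$, so that (1) holds. In Case 3, (4) holds because $f$ is not affine. In the other cases it holds because $S$ is not everywhere tangent to $V_2\oplus\cdots\oplus V_s$. We have also verified (5).

Finally, $\rr^m$ has the Bernstein property exactly when $m\leq7$ \cite{Simons,BDG,HS}. All left-invariant sub-Riemannian metrics on $\hh^1$ are isometric. There, a complete, connected, two-sided, stable, non-characteristic $C^2$ surface is a vertical plane \cite{HRR}. This proves the last assertion.\qed

\subsection{Proof of \Cref{thm_slope}}
Assume (1), and fix a unit vector $X_1\in V_1$. Let $E$ be a global minimizer with $0\in\partial E$ and $|\nu_E-X_1|\leq\kappa$ almost everywhere. Let $\Lambda$ be given by \Cref{prop_height} for $\sigma=\eta_1$. By (M1),
\[
\int_{B_{\Lambda r}}\big(1-\langle\nu_E,X_1\rangle\big)\,d\mu_E\leq C\kappa^2\Lambda^qr^q.
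\]
Hence, if $\kappa=\kappa(X_1)$ is small, $|x_1|\leq\eta_1r$ on $\partial E\cap B_r$ for every $r$. Then \eqref{eq_liouville} holds, and $E$ is a vertical half-space. Cover the unit sphere of $V_1$ with finitely many balls of center $X_1$ and radius $\kappa(X_1)/2$, and let $L$ be the smallest of these radii. Up to a sign, the horizontal normal of a graph of slope at most $L$ stays within distance $L$ of the direction of the graph. Thus (2) follows.

Conversely, let some bracket form have rank two, and fix $L>0$. If $m=2$, Case 2 of \Cref{sec_proof_main} provides a counterexample of slope $0$. If $m\geq3$, use the coordinates of \Cref{sec_coord}, with $n=1$ and $l\geq1$, and set
\[
F=\frac1L\int_0^{x_1}\sqrt{1+a_1^2\varsigma^2}\,d\varsigma-\tau-z_1.
\]
Its level sets are lifts of the translation-invariant minimal graphs of the Riemannian Heisenberg group found in \cite{FMP}. By \eqref{eq_tau},
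\[
\nu_F=\frac1{\sqrt{1+L^2}}\left(X_1-L\,\frac{a_1x_1Y_1+Z_1}{\sqrt{1+a_1^2x_1^2}}\right).
\]
This field is divergence-free, and $X_1F\geq1/L$. Therefore $\{F=0\}$ is an entire intrinsic graph of slope $L$. It bounds a global minimizer by \Cref{prop_calibration}, and it is not a vertical hyperplane. Hence (2) fails.\qed

\begin{thebibliography}{99}
\small
\bibitem{AKL} L. Ambrosio, B. Kleiner and E. Le Donne. Rectifiability of sets of finite perimeter in Carnot groups: existence of a tangent hyperplane. \emph{J. Geom. Anal.} 19 (2009), 509--540.
\bibitem{BSV} V. Barone Adesi, F. Serra Cassano and D. Vittone. The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations. \emph{Calc. Var. Partial Differential Equations} 30 (2007), 17--49.
\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti. Minimal cones and the Bernstein problem. \emph{Invent. Math.} 7 (1969), 243--268.
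\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni. \emph{Stratified Lie groups and potential theory for their sub-Laplacians}. Springer, 2007.
\bibitem{Bony} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19 (1969), 277--304.
\bibitem{Campanato} S. Campanato. Propriet\`a di una famiglia di spazi funzionali. \emph{Ann. Scuola Norm. Sup. Pisa} 18 (1964), 137--160.
\bibitem{CCM} L. Capogna, G. Citti and M. Manfredini. Smoothness of Lipschitz minimal intrinsic graphs in Heisenberg groups $\hh^n$, $n>1$. \emph{J. Reine Angew. Math.} 648 (2010), 75--110.
\bibitem{DLR} M. Dajczer, J. H. de Lira and J. Ripoll. An interior gradient estimate for the mean curvature equation of Killing graphs and applications. \emph{J. Anal. Math.} 129 (2016), 91--103.
\bibitem{DGNP} D. Danielli, N. Garofalo, D.-M. Nhieu and S. D. Pauls. The Bernstein problem for embedded surfaces in the Heisenberg group $\hh^1$. \emph{Indiana Univ. Math. J.} 59 (2010), 563--594.
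\bibitem{DS} D. De Silva and O. Savin. A note on higher regularity boundary Harnack inequality. \emph{Discrete Contin. Dyn. Syst.} 35 (2015), 6155--6163.
\bibitem{FMP} C. B. Figueroa, F. Mercuri and R. H. L. Pedrosa. Invariant surfaces of the Heisenberg groups. \emph{Ann. Mat. Pura Appl.} 177 (1999), 173--194.
\bibitem{FS} G. B. Folland and E. M. Stein. \emph{Hardy spaces on homogeneous groups}. Princeton University Press, 1982.
\bibitem{FSS} B. Franchi, R. Serapioni and F. Serra Cassano. On the structure of finite perimeter sets in step 2 Carnot groups. \emph{J. Geom. Anal.} 13 (2003), 421--466.
\bibitem{GN} N. Garofalo and D.-M. Nhieu. Isoperimetric and Sobolev inequalities for Carnot--Carath\'eodory spaces and the existence of minimal surfaces. \emph{Comm. Pure Appl. Math.} 49 (1996), 1081--1144.
\bibitem{GT} D. Gilbarg and N. S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 2001.
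\bibitem{GPV} G. Giovannardi, A. Pinamonti and S. Verzellesi. Curvature estimates for minimal hypersurfaces in the Heisenberg group. arXiv:2409.20359.
\bibitem{GV} G. Giovannardi and S. Verzellesi. The Bernstein problem in higher dimensional Heisenberg groups. arXiv:2610.13913.
\bibitem{GuT} C. E. Guti\'errez and F. Tournier. Harnack inequality for a degenerate elliptic equation. \emph{Comm. Partial Differential Equations} 36 (2011), 2103--2116.
\bibitem{HS} R. Hardt and L. Simon. Area minimizing hypersurfaces with isolated singularities. \emph{J. Reine Angew. Math.} 362 (1985), 102--129.
\bibitem{HRR} A. Hurtado, M. Ritor\'e and C. Rosales. The classification of complete stable area-stationary surfaces in the Heisenberg group $\hh^1$. \emph{Adv. Math.} 224 (2010), 561--600.
\bibitem{KKLS} J. Kinnunen, R. Korte, A. Lorent and N. Shanmugalingam. Regularity of sets with quasiminimal boundary surfaces in metric spaces. \emph{J. Geom. Anal.} 23 (2013), 1607--1640.
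\bibitem{Landis} E. M. Landis. \emph{Second order equations of elliptic and parabolic type}. American Mathematical Society, 1998.
\bibitem{LNPV} E. Le Donne, L. Nalon, N. Paddeu and S. Verzellesi. Hypergenerated Carnot groups. arXiv:2503.24161.
\bibitem{Monti} R. Monti. Lipschitz approximation of $\hh$-perimeter minimizing boundaries. \emph{Calc. Var. Partial Differential Equations} 50 (2014), 171--198.
\bibitem{MV} R. Monti and D. Vittone. Height estimate and slicing formulas in the Heisenberg group. \emph{Anal. PDE} 8 (2015), 1421--1454.
\bibitem{Moser} J. Moser. On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 14 (1961), 577--591.
\bibitem{PSV} A. Pinamonti, G. Stefani and S. Verzellesi. Lipschitz approximation of almost $\G$-perimeter minimizing boundaries in plentiful groups. arXiv:2312.15473.
\bibitem{Savin} O. Savin. Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations} 32 (2007), 557--578.
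\bibitem{Simons} J. Simons. Minimal varieties in Riemannian manifolds. \emph{Ann. of Math.} 88 (1968), 62--105.
\bibitem{Tralli} G. Tralli. A certain critical density property for invariant Harnack inequalities in H-type groups. arXiv:1302.4999.
\end{thebibliography}
\end{document}
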